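\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\fC}{\mathbf{C}}
\newcommand{\fD}{\mathbf{D}}
\newcommand{\supp}{\operatorname{supp}}

\title[Rank greater than $g/3$ in $\cH(2g-2)$]{Affine Invariant Subvarieties of Rank Greater than $g/3$ in $\cH(2g-2)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $g$, we classify the affine invariant subvarieties of $\cH(2g-2)$ whose rank is at least $2$ and greater than $g/3$. Apart from the $(1,1,1,7)$-locus, all of them are full loci of branched covers. This extends the theorem of Saldin--Yang on $\cH(6)$ to all genera, lowers the threshold $(g+1)/2$ of Apisa--Wright, and determines all higher rank orbit closures in $\cH(8)$. The bound $g/3$ is sharp.
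\end{abstract}

\maketitle

\section{Introduction}

Translation surfaces $(X,\omega)$ of genus $g$ are sorted into strata according to the zeros of $\omega$, and $\mathrm{GL}_2^+(\bR)$ acts on each stratum. This paper concerns the \emph{minimal stratum} $\cH(2g-2)$, where $\omega$ has a single zero.

By theorems of Eskin--Mirzakhani, Eskin--Mirzakhani--Mohammadi and Filip \cite{EM,EMM,FilB}, the closure of an orbit is an \emph{affine invariant subvariety} $\cM$: it is algebraic, and it is locally a finite union of real linear subspaces in period coordinates. The image of its tangent space in absolute cohomology is symplectic \cite{AEM}, and half the dimension of this image is the \emph{rank} of $\cM$. One calls $\cM$ \emph{arithmetic} when its linear equations can be taken rational.

Apisa--Wright \cite{AW} showed that a subvariety of $\cH(2g-2)$ of rank at least $(g+1)/2$ is a component of the stratum or a \emph{quadratic double}, that is, the locus of holonomy double covers of a component of a stratum of quadratic differentials. In rank $g/2$, Apisa--Aulicino \cite{AA} proved that the only nonarithmetic example of rank at least $2$ is the $(1,1,1,7)$-locus of Eskin--McMullen--Mukamel--Wright \cite{EMMW}. Saldin--Yang \cite{SY} recently settled the arithmetic case for $g=4$. We treat every rank above $g/3$.

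\begin{thm}\label{thm:main}
Let $\cM\subset\cH(2g-2)$ be an affine invariant subvariety of rank $r\ge2$, and suppose that $r>g/3$. Then $\cM$ is one of the following:
\begin{enumerate}
\item a connected component of $\cH(2g-2)$;
\item the quadratic double of a component of $\cQ(2g-3,-1^{4r-2g+1})$, with $g\le 2r$;
\item a full locus of degree three covers of a component of $\cH(2r-2)$, branched only over the zero, with $g=3r-1$;
\item the $(1,1,1,7)$-locus in $\cH(6)$.
\end{enumerate}
\end{thm}

See \cite[Section~1.2]{AWD} for full loci of covers. The inequality cannot be relaxed to $r\ge g/3$, because the $(1,2,2,11)$-locus of \cite{EMMW} is a nonarithmetic subvariety of rank $2$ in $\cH(10)$. Taking $g=4$ recovers the main theorem of \cite{SY}, which we do not use. We single out two further consequences.

\begin{cor}
Every affine invariant subvariety of rank at least $2$ in $\cH(8)$ is a full locus of branched covers. Those of rank $2$ are loci of triple covers of $\cH(2)$.
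\end{cor}

\begin{cor}
No affine invariant subvariety of $\cH(2g-2)$ has rank strictly between $(g+1)/3$ and $g/2$. For even $g\ge6$, those of rank $g/2$ are the quadratic doubles of the components of $\cQ(2g-3,-1)$.
\end{cor}

The arguments of \cite{AW,AA,SY} classify boundary subvarieties and then reconstruct $\cM$. We work instead with a surface filled by a single equivalence class of horizontal cylinders. Its horizontal saddle connections generate a polyhedral cone. Those on an extreme ray can be made short and then rotated, and during the rotation they travel past all the other horizontal saddle connections. Each half turn imposes linear constraints. The bound on the genus provides a class with at most two cylinders and a ray with at most three saddle connections, and in this range the constraints can be solved. The involution in case (2) comes from the Torelli theorem, and case (4) is identified using \cite{AA}.

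Several ingredients are adapted from earlier work. Lemma~\ref{lem:degen} is a version of the rank-reducing half of the Cylinder Degeneration Dichotomy of Apisa--Wright and Mirzakhani \cite[Theorem~5.1]{AW}. Lemma~\ref{lem:width} is a form of Apisa's overcollapsing argument \cite{ApiB}, and Lemma~\ref{lem:nested} uses cylinder proportions as in Nguyen--Wright \cite{NW}. The half turn resembles the flips of Bridgeland--Smith \cite{BS}. Monodromy around the boundary was used to constrain linear subvarieties by Benirschke--Dozier--Grushevsky \cite{BDG}.

For strata with any number of zeros, orbit closures were classified in genus $2$ by McMullen \cite{McM}. In genus $3$, those of higher rank were classified by Aulicino, Nguyen and Wright \cite{NW,ANW,AN1,AN2}, and Apisa \cite{ApiS} later found a short proof. In arbitrary genus, Mirzakhani--Wright \cite{MWF} treated full rank, Apisa \cite{ApiH} treated hyperelliptic components, and Yang \cite{Yang} proved general inequalities between rank and rel.

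\section{Surfaces Filled by One Equivalence Class}

\subsection{Preliminaries}

Fix $\cM\subset\cH(2g-2)$ of rank $r\ge2$. We work on the orbifold that immerses onto $\cM$, so that each surface has a tangent space $T\otimes\bC$. By Poincar\'e duality we view $T$ as a $2r$-dimensional symplectic subspace of $H_1(X;\bR)$. We write $x\cdot y$ for the intersection pairing and $[x]$ for the symplectic projection of $x$ to $T$. Thus $v\cdot x=v\cdot[x]$ for $v\in T$. Every saddle connection is a loop, so it has a projection. Along a path we identify homology groups by parallel transport. A path in the stratum that starts in $\cM$ and has periods in $T\otimes\bC$ stays in $\cM$.

Cylinders are \emph{equivalent} if their core curves have proportional projections. We use the following facts.
\begin{itemize}
\item If $\fC$ is an equivalence class, with heights $h_C$ and core curves $\gamma_C$, then $\sigma_\fC=\sum_{C\in\fC} h_C\gamma_C$ lies in $T$. Hence $\fC$ may be sheared and stretched within $\cM$ \cite{WriC}.
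\item Some horizontally periodic surface in $\cM$ has at least $r$ horizontal equivalence classes \cite[Theorem~1.10]{WriC}.
\item Since there is only one zero, disjoint cylinders have linearly independent core curves. In particular there are at most $g$ of them; see \cite[Section~3]{SY}.
\end{itemize}

The first lemma is the cylinder rigidity of \cite[Lemma~4.2]{ApiM}.

\begin{lem}\label{lem:persist}
If one cylinder of an equivalence class persists along a path in $\cM$, then the whole class persists and remains an equivalence class. Its ratios of heights and of circumferences are constant.
\end{lem}

\begin{proof}
On a nearby surface, the class $\fC$ is contained in a class $\fC'$. An element of $T$ in the span of the core curves of $\fC'$ equals its own projection, so such elements form a line. Thus $\sigma_\fC$ and $\sigma_{\fC'}$ are proportional. Independence of the core curves gives $\fC'=\fC$ and the claim about heights. The claim about circumferences holds by definition. As these ratios are locally constant, no cylinder of $\fC$ can degenerate before the others.
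\end{proof}

Suppose that a set $V$ of disjoint saddle connections shrinks along a path in $\cM$, and that the surfaces converge, in the partial compactification of \cite{MWB,CW}, to the finite area surface $Y$ obtained by contracting $V$. We allow $Y$ to be disconnected, and we call its zeros and marked points \emph{vertices}. They correspond to the boundary curves of a regular neighborhood of $\bigcup V$. Thus each $s\in V$ has a vertex $s^+$ on its left and a vertex $s^-$ on its right.

\begin{lem}\label{lem:degen}
Suppose that the projections of the elements of $V$ span a line $\bR\eta$. Then there is a nonconstant function $x$ on the vertices of $Y$ such that $\eta\cdot e$ is the increment of $x$ along $e$ for each saddle connection $e$ of $Y$, and
\[
\eta=\pm\sum_{s\in V}\bigl(x(s^+)-x(s^-)\bigr)s .
\]
\end{lem}

\begin{proof}
By \cite[Theorem~1.2]{CW}, $T\cap V^\perp$ is the tangent space at $Y$ to a boundary invariant subvariety. Its image in the absolute cohomology of $Y$ is symplectic, and the intersection forms of $X$ and $Y$ agree on it \cite[Corollary~3.5 and Lemma~3.6]{AW}. Now $T\cap V^\perp=T\cap\eta^\perp$, and $\eta$ spans the kernel of the form on this space. So $\eta$ vanishes in the absolute cohomology of $Y$, and is the coboundary of a function $x$. Dually, $\eta=\pm\sum_v x(v)\lambda_v$, where $\lambda_v$ is the boundary curve around the vertex $v$. Writing each $\lambda_v$ as a signed sum of elements of $V$ gives the formula.
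\end{proof}

A \emph{cross curve} of a cylinder is a saddle connection inside it that joins its two boundary components.

\begin{cor}\label{cor:single}
Let $\fC$ be an equivalence class such that no saddle connection borders $\fC$ on both sides. If the cylinders of $\fC$ have exactly one cross curve $\delta$ perpendicular to the core curves, then $\delta\in T$.
\end{cor}

\begin{proof}
Collapse $\fC$, and apply Lemma~\ref{lem:degen} with $V=\{\delta\}$.
\end{proof}

We will recognize quadratic doubles by means of the subgroup
\[
\Lambda=\{x\in H_1(X;\bZ): 2[x]\in H_1(X;\bZ)\}.
\]

\begin{lem}\label{lem:torelli}
If $\Lambda=H_1(X;\bZ)$, then $\cM$ is as in (1) or (2) of Theorem~\ref{thm:main}.
\end{lem}

\begin{proof}
The map $J(x)=2[x]-x$ is an integral symplectic involution. By Filip \cite{FilA}, $T$ is compatible with the Hodge decomposition, so $J$ is an automorphism of the polarized Jacobian of $X$. If $J$ is the identity, we are in case (1). Otherwise, the Torelli theorem \cite[Theorem~12.1]{Mil} gives a nontrivial involution $\tau$ of $X$ that induces $\pm J$. Then $\tau^*\omega=\pm\omega$, and $\tau$ fixes the zero. The zero has even order, so $\tau^*\omega=-\omega$, and $T$ is the $(-1)$-eigenspace of $\tau$. Thus $\cM$ and the quadratic double determined by $X/\tau$ share an open set, and hence coincide. The quotient has genus $g-r$ and a zero of order $2g-3$. Its other singularities are simple poles, so there are $4r-2g+1$ of them.
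\end{proof}

\subsection{Facets}

A surface is \emph{filled} by an equivalence class if the class is horizontal and its closure is the whole surface.

\begin{lem}\label{lem:fill}
For each equivalence class $\fC$, some surface in $\cM$ is filled by a class with the same number of cylinders and the same ratios of circumferences.
\end{lem}

\begin{proof}
Make $\fC$ horizontal, and shear the surface so that it has no vertical saddle connection. Contract the complement of $\fC$ vertically by a factor tending to $0$. This path lies in $\cM$. The vertical flow is minimal, so vertical segments in the complement of $\fC$ have bounded length, and by compactness so do nearly vertical ones. Hence only finitely many saddle connections in the complement have horizontal length less than $1$, and none has horizontal length $0$. The path therefore stays in a compact set, and any limit point is as required.
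\end{proof}

From now on, $X$ is filled by a class $\fD$ of one or two cylinders $D_i$, with heights $h_i$, circumferences $c_i$ and core curves $\gamma_i$. Put $\sigma=\sigma_\fD$ and $T_0=T\cap\sigma^\perp$. Each $[\gamma_i]$ is a positive multiple of $\sigma$, and the kernel of the form on $T_0$ is $\bR\sigma$.

The $2g-1$ horizontal saddle connections, oriented to the right, are the \emph{edges}. The tops and bottoms of the cylinders are the \emph{sides}. Each edge appears once on a top and once on a bottom, and these appearances $d,\bar d$ are its \emph{darts}. Consecutive darts on a side meet at a \emph{corner}. The words \emph{follow} and \emph{precede} refer to immediate neighbors on a side, oriented so that its cylinder is on the left. If $v\in T$ is positive on all edges, then replacing $\operatorname{Re}\omega$ by $v$ gives a surface in $\cM$ with the same cylinder diagram.

The edges span the orthogonal complement of the core curves, so their projections span $T_0$. These projections generate a pointed polyhedral cone of dimension $2r-1$. The sum of all edges is $\sum\gamma_i$, so $\sigma$ lies in the interior of the cone.

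\begin{defn}
A \emph{facet} is the set $F$ of all edges whose projections lie on a given extreme ray of this cone. We write $[F]$ for a generator of the ray. A facet is \emph{small} if it has at most two edges. It is \emph{isolated} if some element of $T$ is positive on $F$ and zero on all other edges.
\end{defn}

There are at least $2r-1$ facets, and an edge need not belong to any. Some $v\in T$ vanishes on $F$ and is positive on the other edges. Letting $\operatorname{Re}\omega$ tend to $v$ contracts $F$ and gives a surface $Y_F$ with the same cylinders. By Lemma~\ref{lem:degen}, $[F]$ is homologous to a linear combination $\eta_F$ of the edges of $F$. This combination is unique up to scale when these edges are linearly independent, and otherwise we fix a choice. The edges that occur in $\eta_F$ with nonzero coefficient form the \emph{support} $\supp F$.

For $v\in T_0$, the \emph{width} of a side is the difference between the largest and smallest partial sums of the numbers $v\cdot e$ along it.

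\begin{lem}\label{lem:width}
For $v\in T_0$, the sum of the widths of the two sides of $D_i$, divided by $h_i$, is independent of $i$.
\end{lem}

\begin{proof}
Add $\pm\varepsilon v$ to $\operatorname{Im}\omega$, and let $h_i^\pm$ be the resulting heights. Then $2h_i-h_i^+-h_i^-$ is $\varepsilon$ times the sum of the widths. Apply Lemma~\ref{lem:persist}.
\end{proof}

An edge is \emph{inner} if its two darts lie on the same cylinder, and \emph{outer} otherwise.

\begin{lem}\label{lem:nested}
Let $s$ be an inner edge of an isolated facet $F$. Shear so that the darts of $s$ are vertically aligned, and let $\fC$ be the class of the vertical cylinder between them. Then $\overline{\fC}$ contains $F$, and $\fC$ meets no other edge. If all edges of $F$ are inner, then no two darts of $F$ are consecutive.
\end{lem}

\begin{proof}
The length of $e\cap\fC$ is $|\sigma_\fC\cdot e|$, and $\sigma_\fC\in T$. So $\fC$ covers the same proportion of every edge of $F$, and for $s$ this proportion is $1$. Now lengthen $F$ indefinitely, keeping the other lengths fixed and the cylinder through $s$ vertical. By Lemma~\ref{lem:persist}, the ratio $(\sigma_\fC\cdot e)/(\sigma_\fC\cdot s)$ is constant. For $e\notin F$ it tends to $0$, so it is $0$.

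In particular, at each end of $s$, the neighboring darts on the top and on the bottom either both belong to $F$ or both do not. Suppose that all edges of $F$ are inner and that two of its darts are consecutive. Going around the zero from their common corner, we find that every edge belongs to $F$, which is absurd.
\end{proof}

\subsection{Rotating a Facet}

An \emph{$F$-run} is a maximal string of consecutive darts of a facet $F$. No side consists only of darts of $F$, since $\sigma$ is interior to the cone.

\begin{lem}\label{lem:turn}
Move each $F$-run from its position following a dart $d$ to the position preceding $\bar d$, and reverse the orientations of the edges of $F$. The resulting diagram is realized by a surface in $\cM$ that is filled by $\fD$ and has $F$ as a facet. In homology, each edge $e\notin F$ is replaced by the sum of $e$ and the edges of the runs that followed its darts. The same holds with ``follow'' and ``precede'' exchanged.
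\end{lem}

\begin{proof}
Choose $v\in T$ that vanishes on $F$ and is positive on the other edges. Consider the periods
\[
\omega_\zeta=v+i\operatorname{Im}\omega+\zeta\operatorname{Re}\omega\in T\otimes\bC,\qquad \zeta=\varepsilon e^{i\theta},
\]
with $\varepsilon$ small. For $0\le\theta\le\pi/2$, replace each side by the broken line with these periods. The broken lines bound annuli, which glue up to a path of surfaces in $\cM$.

At $\theta=\pi/2$ the runs are vertical. Each run and the dart $d$ that it follows make a convex corner of the annulus, and so span a thin triangle in it. These triangles have disjoint interiors. Cut off each triangle and reglue it along $\bar d$. If both darts of an edge carry a triangle, this means replacing the edge by the other diagonal of the trapezoid they form. We obtain a presentation of the same surface by annuli, with the new diagram and the stated homology classes. Use this presentation for $\pi/2\le\theta\le\pi$. At $\theta=\pi$ all edges are horizontal again, and $v$ shows that $F$ is a facet. Negative values of $\theta$ give the last statement.
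\end{proof}

To \emph{rotate} $F$ is to repeat this move. Each move is a \emph{step}, and the successive surfaces are the \emph{times} of the rotation. The diagram of $Y_F$ does not change, so we keep the names of the edges outside $F$. The darts of $F$ are called \emph{visitors}. Each visitor sits at a corner of $Y_F$. At each step it \emph{crosses} the edge that its run follows, and arrives at the next corner around the same vertex. Since $X$ has one zero, every vertex of $Y_F$ has a visitor. Hence every corner is eventually visited and every edge is eventually crossed. The \emph{load} $f(e)$ of an edge at a step is the total length of the visitors that cross it, with the lengths in $F$ normalized once and for all. Thus $[e]$ is replaced by $[e]+f(e)[F]$.

Two facets are \emph{compatible} if their rays span a two-dimensional face of the cone, and the edges projecting into this face are linearly independent in $H_1(X;\bR)$.

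\begin{lem}\label{lem:compat}
Let $F$ and $G$ be compatible, write $\eta_G=\sum z(e)e$, and rotate $F$ in either direction. At every time there is a facet compatible with $F$ that has the same support and coefficients as $G$; we still call it $G$. At every step:
\begin{enumerate}
\item[(i)] the loads of the edges of $\supp G$ are proportional to their lengths, whose ratios therefore never change;
\item[(ii)] $\sum_{s\in F}z_s s$ is a multiple of $\eta_F$, where $z_s$ is the sum of $z$ over the edges crossed by the two visitors of $s$. The multiple is nonzero if some edge of $\supp G$ is crossed.
\end{enumerate}
\end{lem}

\begin{proof}
Some element of $T$ vanishes on the edges of the face and is positive on the others, and a step does not change its values. So these edges again form a two-dimensional face. Their span is unchanged, so they remain independent. Let $G'$ be the facet other than $F$ in the new face. Its projection lies in the plane spanned by $[F]$ and $[G]$. After scaling, $\eta_{G'}$ is therefore congruent to $\eta_G$ modulo the span of $F$, and by independence it has the same coefficients.

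The vectors $[e]+f(e)[F]$ with $e\in\supp G$ all lie on the ray of $G'$, which gives (i). The difference $\eta_{G'}-\eta_G=\sum z_ss$ lies in $T$ and in the span of $F$, so it is a multiple of $\eta_F$. Its projection is $\sum z(e)f(e)[F]$. If the loads on $\supp G$ are nonzero, then by (i) the sum $\sum z(e)f(e)$ is a nonzero multiple of the period of $\eta_G$. This gives (ii).
\end{proof}

A step is \emph{active} for $G$ if some edge of $\supp G$ is crossed. By (i), all of them are then crossed.

\subsection{Surfaces Filled by Two Cylinders}

Let $\fD=\{D_1,D_2\}$, and let $S_{ij}$ be the set of edges on the top of $D_i$ and the bottom of $D_j$. The sets $S_{12}$ and $S_{21}$ are nonempty, and the only homological relation among the edges says that these two sets have the same sum. A facet is \emph{special} if it contains all outer edges. When $F$ is rotated, an edge outside $F$ stays in its set $S_{ij}$.

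Going around a vertex, an edge of $S_{12}$ leads between the top of $D_1$ and the bottom of $D_2$, while an edge of $S_{21}$ leads between the other two sides. Hence:
\begin{equation}\label{eq:inner}
\text{a vertex with corners on both pairs of sides lies on an inner edge.}
\end{equation}
In particular, $X$ has an inner edge.

A \emph{frame} is a set $\cB$ of facets whose projections form a basis of $T_0$. Expanding $\sigma$ in terms of the $\eta_G$ with $G\in\cB$ gives a combination of edges $\sigma_\cB$. It is homologous to $h_1\gamma_1+h_2\gamma_2$, so its coefficients are
\[
h_1\text{ on }S_{11},\quad h_2\text{ on }S_{22},\quad t_{12}\text{ on }S_{12},\quad t_{21}\text{ on }S_{21},\qquad\text{where } t_{12}+t_{21}=h_1+h_2.
\]
Every edge with nonzero coefficient lies in the support of a facet of $\cB$. The frame is \emph{two-sided} if $t_{12}t_{21}\ne0$, and \emph{one-sided} otherwise. It is \emph{adapted} to $F$ if the restriction of $\sigma_\cB$ to $F$ is nonzero. In that case $F\in\cB$, and $\eta_F$ is proportional to this restriction.

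\begin{lem}\label{lem:frames}
Let $F$ be a facet, and let $w_{ij}$ be the total length of $F\cap S_{ij}$.
\begin{enumerate}
\item Some frame is adapted to $F$. If $F$ contains an inner edge, then every frame is, and $F$ spans a two-dimensional face with each other facet.
\item If some frame is two-sided, then it is adapted to $F$, and $F=\supp F$ is isolated with $w_{12}=w_{21}$.
\item If a frame adapted to $F$ has $t_{12}\neq0$, then $(w_{11}+w_{12},\,w_{22}+w_{12})$ is a positive multiple of $(c_1,c_2)$. The same holds with $21$ in place of $12$.
\item If $\supp F$ consists of inner edges, then $F=\supp F$ is isolated, and it is compatible with every other nonspecial facet.
\item If $c_1=c_2$, and $F$ is isolated with exactly one dart on each side, then $h_1=h_2$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) For some $\lambda>0$, the vector $\sigma-\lambda[F]$ lies in a proper face of the cone. This face does not contain $[F]$, since $\sigma$ is interior. Choose a basis of facets for the face, add $F$, and extend to a frame. If $F$ contains an inner edge, then every $\sigma_\cB$ is nonzero on $F$. So $F$ belongs to every frame, and the other facets span a hyperplane. The cone is then a pyramid whose apex is the ray of $F$.

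For the next three parts, take a frame adapted to $F$, and let $u$ be the coordinate of $[F]$ in this basis. It has the same sum on $S_{12}$ as on $S_{21}$.

(2) Every edge lies in the support of a facet of a two-sided frame. So $u$ vanishes on all edges outside $F$.

(3) All edges on the top of $D_1$ and the bottom of $D_2$ lie in facets of the frame. Evaluating $u$ on these two sides gives the proportionality. The multiple is positive by (2) if the frame is two-sided, and because $\supp F$ avoids $S_{21}$ otherwise.

(4) Say $t_{12}\ne0$. Then $u$ vanishes on $S_{12}$ and on the inner edges outside $F$. It is nonnegative on the cone by (1), so it also vanishes on $S_{21}$. Thus $F$ is isolated and has only inner edges. The face spanned by $F$ and another facet $G$ then contains only the edges of $F\cup G$.

(5) The darts of $F$ have a common length $w$. Take $v\in T_0$ that equals the length on $F$ and is negative on all other edges. Every side has width $w$, and Lemma~\ref{lem:width} applies.
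\end{proof}

A facet as in (4) is called \emph{inner}. By Lemma~\ref{lem:compat}, it remains an inner facet when any other nonspecial facet is rotated. An \emph{inner pair} is a facet $\{s_1,s_2\}$ with $s_i\in S_{ii}$. For an inner pair with lengths $w_1,w_2$, the class in Lemma~\ref{lem:nested} consists of one cylinder in each $D_i$. We call their core curves $\beta_1,\beta_2$ the \emph{nested curves}. They satisfy $w_1\beta_1+w_2\beta_2\in T$, and together with the edges they generate $H_1(X;\bZ)$.

\section{Proof of Theorem~\ref{thm:main}}

\subsection{Subvarieties of Rank Greater than \texorpdfstring{$g/3$}{g/3}}

Assume from now on that $g<3r$. Some surface in $\cM$ has at least $r$ horizontal equivalence classes and at most $g$ horizontal cylinders. By Lemma~\ref{lem:fill}, some surface in $\cM$ is therefore filled by a class of one or two cylinders. There are two possibilities.
\begin{itemize}
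\item \textbf{Case A:} Some surface in $\cM$ that is filled by a class of two cylinders has a small facet.
\item \textbf{Case B:} There is no such surface.
\end{itemize}

\subsubsection{Proving Case A}

In this part all surfaces are filled by two cylinders, labelled so that $c_1\ge c_2$.

\begin{lem}\label{lem:small}
A small facet $F$ is not special. If $F=\{s_1,s_2\}$, then $Y_F$ has three vertices $v_0,v_1,v_2$, and $s_i$ has one visitor at $v_0$ and one at $v_i$. If the angle at $v_i$ is $2\pi\kappa_i$, then $\kappa_0+\kappa_1+\kappa_2=2g-3$.
\end{lem}

\begin{proof}
A facet with one edge is not special, so let $F=\{s_1,s_2\}$. A regular neighborhood of $s_1\cup s_2$ is a one-holed torus or a pair of pants. The function $x$ of Lemma~\ref{lem:degen} is nonconstant, so it is a pair of pants. The formula counts the edges of $Y_F$.

If $F$ were special, then $D_1$ and $D_2$ would lie in different components of $Y_F$, and one component would have a single vertex. For $v=[F]$, the sides in that component would have width $0$. By Lemma~\ref{lem:width} all sides would, and so $[F]\in\bR\sigma$. This is impossible because $\sigma$ is interior to the cone.
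\end{proof}

The next lemma lets us reach the edges that lie in no support.

\begin{lem}\label{lem:complete}
Let $F$ be a small facet, and let $L\subset H_1(X;\bZ)$ be a subgroup that contains all edges outside $S_{21}$. Suppose that no edge of $F$ ever lies in $S_{21}$ as $F$ is rotated, and that $\beta_2\in L$ whenever $F$ is an inner pair. Then $L$ contains all edges.
\end{lem}

\begin{proof}
The group $L$ contains $F$, so we may work in the relative homology of $Y_F$. Each corner on the top of $D_2$ is visited at some time. The edge of the visitor then lies in $S_{22}$, so $F$ is an inner pair by Lemma~\ref{lem:frames}(3). The nested curve $\beta_2\in L$ is a path across $D_2$ from some corner of the bottom to the given corner. The edges on the bottom of $D_2$ lie in $L$. Comparing the paths to the two ends of an edge on the top shows that this edge lies in $L$.
\end{proof}

We first treat the case $c_1=c_2$, and we assume it through Proposition~\ref{prop:equal}. By Lemma~\ref{lem:frames}(3), every facet has $w_{11}=w_{22}$. A small facet is thus an inner pair with equal lengths, or it consists of outer edges. The fact that $2g-3$ is odd enters through the following lemma.

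\begin{lem}\label{lem:four}
Let $G$ be compatible with $F=\{s_1,s_2\}$, and suppose that all four visitors cross $\supp G$ at every active step. Then $\supp G$ has three edges $e_0,e_1,e_2$.

Suppose also that $\eta_F=s_1+s_2$, and that $e_0$ is crossed twice at every active step. Then $\eta_G$ is proportional to $2e_0+e_1+e_2$, and $[F]\cdot[G]=0$. Just before an active step, the visitors at $v_0$ follow the two different darts of $e_0$.
\end{lem}

\begin{proof}
Any one visitor detects whether a step is active. So the set of active steps is periodic with period $2\kappa_i$ for each $i$, and hence with period $2\kappa$, where $\kappa=\gcd(\kappa_0,\kappa_1,\kappa_2)$. Let $n$ be the number of active steps in such a period. The edges of $\supp G$ have $n\kappa_i/\kappa$ ends at $v_i$, so
\[
2\,|\supp G|=n\,(\kappa_0+\kappa_1+\kappa_2)/\kappa .
\]
The quotient on the right is odd and at least $3$, while $|\supp G|\le4$. Hence $|\supp G|=3$, $n=2$, and each $\kappa_i$ equals $\kappa$.

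Now make the additional assumptions. In one period, an end at $v_0$ is crossed twice and any other end once. The edge $e_0$ is crossed four times, so it is a loop at $v_0$. Therefore $e_1$ and $e_2$ avoid $v_0$, and $[F]\cdot[G]=0$ by Lemma~\ref{lem:degen}.

Consider the surface just before an active step, and label the edges so that the visitor at $v_i$ follows $e_i$. Let $w_i$ be the length of $s_i$. By Lemma~\ref{lem:compat}(i), we may take the lengths of $e_0,e_1,e_2$ to be $w_1+w_2,w_1,w_2$, and these are their loads at every active step. If $e_1$ and $e_2$ share a vertex, its visitor crosses each of them at some step, so $w_1=w_2$.

On this surface we rotate $G$ backwards, so that the $G$-runs preceding the darts of $F$ cross $s_1$ and $s_2$. By Lemma~\ref{lem:compat}(ii), the sum of these runs is a multiple of $\eta_G$. In particular they contain only $e_0,e_1,e_2$. Consecutive edges of a run share a vertex of $Y_F$, and no run contains both darts of an edge.

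Suppose that the two visitors at $v_0$ form a single $F$-run, say with $s_1$ first. Then the load of $s_1$ is at least $2w_1+w_2$. The edge $s_2$ is crossed by a single run, which avoids $e_0$, so its load is at most $2w_2$. This contradicts Lemma~\ref{lem:compat}(i).

So the visitors at $v_0$ follow different darts of $e_0$, one on a top and one on a bottom. Since $\eta_F=s_1+s_2$, Lemma~\ref{lem:degen} gives
\[
x(v_1)-x(v_0)=x(v_0)-x(v_2)\ne0 .
\]
As $[F]\cdot e_i=0$, each $e_i$ is a loop at $v_i$. The four runs are thus single darts, and their sum is $2e_0+e_1+e_2$.
\end{proof}

\begin{lem}\label{lem:pair}
Some surface has an inner pair.
\end{lem}

\begin{proof}
Suppose not, and rotate a small facet $F$. Its edges are outer at all times. So at each step the two visitors of an edge $s\in F$ either both cross outer edges, or cross one edge of $S_{11}$ and one of $S_{22}$. In the second case $s$ moves between $S_{12}$ and $S_{21}$. This case occurs, since $X$ has an inner edge.

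We first find an inner facet. Let $G$ be a facet containing an inner edge. If $G$ is not compatible with $F$, then their face contains all outer edges, and any third facet is inner. Suppose that $G$ is compatible with $F$ and is not inner. Its support contains inner and outer edges, so $\eta_G$ determines $t_{12}$ and $t_{21}$ for every frame at every time. Take $s\in F$ that moves between $S_{12}$ and $S_{21}$. Using frames adapted to $F$, we see that $s\in\supp F$ is equivalent both to $t_{12}\ne0$ and to $t_{21}\ne0$. The frames are therefore two-sided, and $\supp G$ meets all four sets $S_{ij}$. Every active step then requires four visitors, and Lemma~\ref{lem:four} gives a contradiction.

Now let $G$ be an inner facet. It is compatible with $F$ and has at least three edges, so at least three visitors cross it at each active step. Exactly three would put different total loads on $G\cap S_{11}$ and $G\cap S_{22}$. Hence all four cross it, and Lemma~\ref{lem:compat}(ii) gives $\eta_F=s_1+s_2$ up to scale. By Lemma~\ref{lem:four}, $G$ has three edges. One of them, $e_0$, is the only edge of $G$ in its set $S_{ii}$, so it is crossed twice at each active step.

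The second part of Lemma~\ref{lem:four} now gives $h_1\ne h_2$. It also gives a time at which the visitors at $v_0$ lie on the top and the bottom of $D_i$. At this time $F$ meets both $S_{12}$ and $S_{21}$, so a frame adapted to $F$ is two-sided. Then $h_1=h_2$ by Lemma~\ref{lem:frames}(2) and (5), a contradiction.
\end{proof}

On a surface with an inner pair we have $h_1=h_2$ by Lemma~\ref{lem:frames}(5), and we take both heights to be $1$. Call a nonspecial facet $G$ \emph{good} if $\eta_G$ is proportional to a single edge, or to the sum of two edges of equal length. In this case $\supp G\subset\Lambda$. Call it \emph{exceptional} if $\eta_G$ is proportional to $2e_0+e_1+e_2$ for three distinct edges.

\begin{lem}\label{lem:good}
On a surface with an inner pair $F$, every nonspecial facet $G$ is good or exceptional. If it is exceptional, then $[F]\cdot[G]=0$. In particular, every inner facet is an inner pair.
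\end{lem}

\begin{proof}
The facet $F=\{s_1,s_2\}$ is good, so let $G\ne F$ and rotate $F$. By Lemma~\ref{lem:compat}(ii), $z_{s_1}=z_{s_2}\ne0$ at each active step. We claim that the number of visitors crossing $\supp G$ is never three.

If at some time $F$ meets both $S_{12}$ and $S_{21}$, then a frame adapted to $F$ has $t_{12}=t_{21}=1$. All coefficients of $\eta_G$ are then equal, and the claim follows. Otherwise, sort the edges into three kinds: inner, in $S_{12}$, and in $S_{21}$. On $\supp G$, the coefficient $z$ depends only on the kind. At every time $s_1$ and $s_2$ have the same kind, and if they are inner they lie on different cylinders. So at each step the visitors of $s_1$ cross the same two kinds as those of $s_2$. With three visitors on $\supp G$, the numbers $z_{s_1}$ and $z_{s_2}$ would differ by a nonzero coefficient. This proves the claim.

If some active step has two visitors on $\supp G$, then one belongs to each $s_i$, and $G$ is good by Lemma~\ref{lem:compat}. Otherwise every active step has four. Then $\supp G$ has three edges by Lemma~\ref{lem:four}, the longest is always crossed twice, and the second part of that lemma applies.
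\end{proof}

\begin{lem}\label{lem:extra}
Let $H$ be a nonspecial facet with $\supp H\subset S_{12}$ and $H\ne\supp H$. Then exactly one other facet contains outer edges, and its support contains both inner and outer edges.
\end{lem}

\begin{proof}
A frame adapted to $H$ has $t_{21}=0$, and $H\setminus\supp H\subset S_{21}$. Among the ends of the edges of $H$, taken in cyclic order around the zero, there are two neighbors of which exactly one belongs to $\supp H$. Hence some vertex of $Y_H$ has visitors from both $H\cap S_{12}$ and $H\cap S_{21}$. By \eqref{eq:inner}, it lies on an inner edge $e$. Let $G$ be the facet of $e$. The coefficients of $\eta_G$ are nonnegative, since the frame is one-sided.

When $H$ is rotated, a visitor from $H\setminus\supp H$ crosses $e$. By Lemma~\ref{lem:compat}(ii), $G$ and $H$ are not compatible. So their face contains all outer edges, and $G$ is not inner by Lemma~\ref{lem:frames}(4).
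\end{proof}

\begin{lem}\label{lem:noexc}
A surface with an inner pair has no exceptional facet.
\end{lem}

\begin{proof}
Choose a counterexample with as many inner pairs as possible, and let $G$ be exceptional. It contains an outer edge, so no facet is special.

Suppose that every facet containing an outer edge is exceptional. Using a frame, write $\sigma=\sigma'+\sigma''$, where $\sigma'$ comes from inner pairs and $\sigma''$ from exceptional facets. These two vectors are nonzero and independent. By Lemma~\ref{lem:good}, $\sigma'$ is orthogonal to the exceptional facets, and $\sigma'=\sigma-\sigma''$ is orthogonal to the inner pairs. So $\sigma'\in\bR\sigma$, which is absurd. Hence some good facet $H$ contains an outer edge, and so does its support.

If some frame were two-sided, then $H$ would consist of one edge from each of $S_{12}$ and $S_{21}$. This gives $t_{12}=t_{21}=1$, whereas the coefficients of $\eta_G$ are unequal. So all frames are one-sided. It follows that $e_1,e_2\in G$ are inner and that $e_0$ is outer, say in $S_{12}$. Every frame then has $t_{21}=0$, and $\supp H\subset S_{12}$.

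A third facet contains an outer edge. Otherwise $[G]$ would be orthogonal to $\sigma$ and to every facet other than $H$. A frame adapted to $H$ would show that it is orthogonal to $H$ too, forcing $[G]\in\bR\sigma$. Therefore $H$ is compatible with $G$, and $H=\supp H$ is small by Lemma~\ref{lem:extra}.

Rotate $H$. Since $G$ persists, every frame at every time has $t_{21}=0$, and no edge of $H$ enters $S_{21}$. An edge of $S_{12}$ leaves this set when one of its visitors crosses an inner edge. So at some time $H$ is an inner pair. The original inner pairs persist, and this contradicts the choice of the surface.
\end{proof}

\begin{prop}\label{prop:equal}
If Case A holds with $c_1=c_2$, then $\cM$ is as in (1) or (2) of Theorem~\ref{thm:main}.
\end{prop}

\begin{proof}
The nested curves of an inner pair satisfy $\beta_1+\beta_2\in T$ and $[\beta_1]=[\beta_2]$, so they lie in $\Lambda$. By Lemma~\ref{lem:torelli}, it suffices to find a surface with an inner pair whose edges all lie in $\Lambda$.

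Suppose first that some surface has an inner pair and no special facet. All its facets are good by Lemmas~\ref{lem:good} and~\ref{lem:noexc}. If some frame is two-sided, we are done. Otherwise we may assume that a frame has $t_{21}=0$, so that all edges outside $S_{21}$ lie in $\Lambda$. Let $H$ be a facet meeting $S_{12}$. In a one-sided frame, inner and outer edges have different coefficients, so no support contains both. Thus $\supp H\subset S_{12}$, and $H=\supp H$ by Lemma~\ref{lem:extra}.

Rotate $H$. The inner pair persists, and the edges change only by elements of $\Lambda$. Suppose that at some time an edge of $H$ lies in $S_{21}$. Then no facet is special, so all are good, and a frame adapted to $H$ has $t_{21}\ne0$. Hence $S_{21}\subset\Lambda$. If there is no such time, Lemma~\ref{lem:complete} applies.

Suppose instead that every surface with an inner pair has a special facet. Take such a surface, using Lemma~\ref{lem:pair}, and let $G$ be its special facet. The other facets are inner pairs, and there are at least two. Rotate one of them, $F=\{s_1,s_2\}$, with lengths normalized to $1$. Another inner pair persists, so there is a special facet at every time. Hence $F$ always remains an inner pair, and in particular isolated. After each step, the projections of the edges of $G$ lie in the plane spanned by $[F]$ and $[G]$, and they are killed by the functional isolating $F$. So they are proportional. The loads on $G$ are therefore proportional to the lengths.

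At a step where an outer edge is crossed, $s_1$ and $s_2$ exchange cylinders. Two visitors cross $S_{12}$ and two cross $S_{21}$. Thus $G$ has no inner edge, and $\eta_G$ is homologous to a multiple of $\xi=\sum_{e\in S_{12}}e$. So $\xi\in T$. The loads are integers with sum $2$ on $S_{12}$, which gives $2[e]=f(e)\xi$ for all $e\in G$. All edges therefore lie in $\Lambda$.
\end{proof}

We turn to unequal circumferences. Let $\phi$ be the golden ratio, which arises from a similar quadratic equation in \cite{AA,SY}.

\begin{prop}\label{prop:golden}
If Case A holds with $c_1>c_2$, then $\cM$ is the $(1,1,1,7)$-locus.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:frames}(3), the support of every nonspecial facet contains an edge in $S_{11}$ and an edge outside $S_{11}$. A small facet $F$ thus has two edges, and it is of one of two types:
\begin{itemize}
\item[(P)] an edge of $S_{11}$ and an edge of $S_{22}$, with lengths in ratio $c_1:c_2$ and coefficients in ratio $h_1:h_2$;
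\item[(Q)] an outer edge and an edge of $S_{11}$, with lengths in ratio $c_2:(c_1-c_2)$ and coefficients in ratio $(h_1+h_2):h_1$.
\end{itemize}
In type Q all frames are one-sided, by Lemma~\ref{lem:frames}(2).

Rotate $F$. Its ratios of lengths and of coefficients do not change. So it is always the same edge that lies in $S_{11}$ in type P, and always the same edge that is outer in type Q. If only type P occurred, no visitor would change cylinder. If only type Q occurred, the visitors of the inner edge would stay on $D_1$. Then all corners at $v_0$ would be on $D_1$, and again no visitor would change cylinder. But $Y_F$ has an outer edge, so both types occur.

Let $s_1$ be the edge that is outer in type Q. Since $c_2/(c_1-c_2)\ne c_2/c_1$, it lies in $S_{11}$ in type P. Comparing the two types gives $c_1/c_2=h_1/h_2=\phi$. We normalize so that $s_1,s_2$ have lengths $\phi,1$ and $\eta_F=\phi s_1+s_2$.

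\emph{Claim. If $F$ is an inner pair, then the support of every other nonspecial facet $G$ has two edges.}

Suppose that it has at least three, and rotate $F$. There are three sorts of step.
\begin{itemize}
\item Both $s_1$ and $s_2$ stay in their sets $S_{ij}$. Each visitor then crosses an edge in the same set as its own edge, and these two sets differ.
\item The type changes. Then $s_2$ changes cylinder, and its visitors cross both $S_{12}$ and $S_{21}$. The support of $G$ avoids one of these sets, as frames are one-sided in type Q.
\item The edge $s_1$ moves between $S_{12}$ and $S_{21}$. Its visitors cross $S_{11}$ and $S_{22}$, while both visitors of $s_2$ cross $S_{11}$. If all four crossed $\supp G$, then Lemma~\ref{lem:compat}(ii) would give $\phi+1=2\phi^2$, which is false.
\end{itemize}
In the last two cases at most three visitors cross $\supp G$, so none of its edges is crossed twice. Thus no edge of $\supp G$ is ever crossed by visitors of $s_1$ and $s_2$ at the same step. At an active step, visitors of both cross $\supp G$, by Lemma~\ref{lem:compat}(ii). The loads due to $s_1$ lie in $\phi\bQ$, and those due to $s_2$ lie in $\bQ$. Hence an edge is crossed by $s_1$ exactly when the ratio of its length to that of some other edge of $\supp G$ lies in $\phi\bQ$. This condition does not depend on the step. However, at least three visitors cross $\supp G$, so one of its edges has an end at $v_0$. This edge is crossed by $s_1$ at one step and by $s_2$ at another. The contradiction proves the claim.

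Let $L$ be the set of integer points in the smallest rational subspace containing $T$. The two coefficients in a two-edge support have ratio $\phi$, so both edges lie in $L$. In the same way, the nested curves of an inner pair lie in $L$.

Take a surface with an inner pair. If it has a special facet, then the other facets are inner pairs by the claim. Rotating one of them to type Q gives a surface with an inner pair and no special facet. On such a surface, rotate an inner pair $F$. There are exactly $2r-1$ facets at each time, because each contains an inner edge and so belongs to every frame. They all persist, and their supports lie in $L$. When $s_1\in S_{12}$, these supports cover all edges outside $S_{21}$. When $s_1\in S_{21}$, they cover all edges outside $S_{12}$. If both possibilities occur, all edges lie in $L$. If not, we may assume that only the first occurs, after applying $-I\in\mathrm{GL}_2^+(\bR)$. Lemma~\ref{lem:complete} then gives the same conclusion. Thus $L=H_1(X;\bZ)$.

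The Galois conjugates of $T$ form a direct sum \cite[Theorem~1.5]{WriF}, and we have shown that this sum is all of $H_1(X;\bR)$. So $\cM$ is algebraically primitive: its field of definition has degree $g/r$. This degree is less than $3$. It is not $1$, since $\gamma_1$ and $\gamma_2$ are independent and have proportional projections. By \cite[Theorem~1.1]{AA}, the only algebraically primitive subvariety without marked points that has rank at least $2$ and quadratic field of definition is the $(1,1,1,7)$-locus.
\end{proof}

\subsubsection{Proving Case B}

Put $m=2r-1$. The hypothesis $g<3r$ says that there are at most $3m$ edges. On a surface with no small facet there are therefore exactly $m$ facets, each with three edges, and $g=3r-1$. Every edge lies in a facet, so all facets are isolated.

In Case B, every surface filled by a class of one or two cylinders has the following property.
\begin{itemize}
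\item[($*$)] For facets $F\ne G$, the total length of the $F$-runs following the darts of an edge $e\in G$ is proportional to the length of $e$. The same holds for the preceding runs.
\end{itemize}
For two cylinders, rotate $F$ by one step. The new surface again has $m$ independent facets covering all edges. The edges of $G$ have proportional projections modulo $[F]$, so they still lie in one facet, and this gives ($*$). For one cylinder, the edges are linearly independent and $\sigma=h_1\sum e$. Expanding $\sigma$ in a basis of facets shows that these $m$ facets cover all edges, and that $\eta_F$ is proportional to $\sum_{e\in F}e$. So all facets are isolated and pairwise compatible, and ($*$) follows from Lemma~\ref{lem:compat}.

\begin{lem}\label{lem:PF}
In Case B, if no two consecutive darts belong to the same facet, then the edges of each facet have equal length.
\end{lem}

\begin{proof}
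Let $B_{ee'}$ be the number of corners between a dart of $e$ and a dart of $e'$. The matrix $B$ is symmetric, nonnegative and irreducible, with row sums $4$. Let $w_F$ be the vector of lengths on $F$, extended by zero. By ($*$), the span $W$ of the $w_F$ is invariant under $B$. By the Perron--Frobenius theorem, the constant vector spans an eigenspace of $B$, so it lies in $W$ or in its orthogonal complement. It is not orthogonal to $w_F$, so it lies in $W$.
\end{proof}

\begin{lem}\label{lem:notwin}
In Case B, no equivalence class consists of two cylinders of equal circumference.
\end{lem}

\begin{proof}
Otherwise such a class fills a surface, by Lemma~\ref{lem:fill}. Choose the lengths $w$ so that each facet has total length $1$ on each side. Each facet then has one \emph{long} edge, of length $1$, and two short edges whose lengths sum to $1$. Every run has length at most $1$.

For a dart $d$, let $y(d)$ be the length of the run following $d$ if it belongs to another facet, and let $y(d)=0$ otherwise. By ($*$), the darts of an edge $e\in G$ satisfy $y(d)+y(\bar d)=\mu_Gw(e)$ for a constant $\mu_G$. The long edge shows that $\mu_G\le2$. Summing over all darts gives $\sum_G2\mu_G=4m$, so every $\mu_G$ equals $2$. The same holds for preceding runs. In particular, each long dart is followed by a run of length $1$.

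Suppose that $d_1d_2$ is a run of two darts. Since $y(d_1)=0$, the length of $d_1$ is at most $1/2$. By symmetry so is that of $d_2$, and so both equal $1/2$. The dart $\bar d_2$ is not followed by $\bar d_1$, since this would give a vertex of angle $2\pi$. Thus $y(\bar d_2)>0$, and $y(d_2)<1$. By symmetry, the run preceding $d_1d_2$ also has length less than $1$, so it is not a long dart.

Every long dart is therefore followed by a long dart. Since $X$ is connected, all edges are long, which is absurd.
\end{proof}

\begin{lem}\label{lem:free}
In Case B, some surface in $\cM$ is filled by one cylinder.
\end{lem}

\begin{proof}
We may start from a surface filled by two cylinders, with $c_1<c_2$ by Lemma~\ref{lem:notwin}. Rescale the facets so that each has total length $\ell_i$ on each side of $D_i$, where $\ell_1<\ell_2$. A facet is either inner, or of the form $\{a,b,s\}$ with $a\in S_{12}$, $b\in S_{21}$ and $s\in S_{22}$. In either case it has a single dart on each side of $D_1$, or a single dart on each side of $D_2$.

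We claim that no facet has consecutive darts. For inner facets this is Lemma~\ref{lem:nested}. Suppose that $\{a,b,s\}$ has consecutive darts. By the same lemma, $s$ is adjacent to $b$ on the top of $D_2$ and to $a$ on the bottom, and it lies to the left of both or to the right of both. These sides have opposite orientations, so exactly one of $a,b$ is followed by $s$; say $b$ is. Then $b$ is followed by just one run of another facet $F$, and this run lies on $D_1$. The edges $a$ and $b$ have equal length. By ($*$), both darts of $a$ are followed by $F$-runs, whose total length equals that of the run following $b$. This is impossible if the $F$-runs on $D_1$ have length $\ell_1$, and also if those on $D_2$ have length $\ell_2$. The claim follows.

By Lemma~\ref{lem:PF}, the edges of each facet have equal length. So each facet has one dart on each side of $D_1$ and two on each side of $D_2$. Given facets $F\ne G$, take $v\in T_0$ equal to $1$ on $F$, to $-1$ on $G$, and to $0$ on the other edges. The sides of $D_1$ have width $1$. A side of $D_2$ has width $1$ if $F$ and $G$ alternate along it, and width $2$ otherwise. Lemma~\ref{lem:width} gives $h_1\le h_2$. If equality holds, then all pairs of facets alternate on both sides of $D_2$.

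Fix a facet $F=\{a,b,s\}$ containing outer edges, and align the darts of $s$. The class in Lemma~\ref{lem:nested} has two cylinders of the same height: a cylinder $C$ through $s$, of circumference $h_2$, and a cylinder $C'$ through $a$ and $b$, of circumference $h_1+h_2$. By the claim, no saddle connection borders this class on both sides. On both boundary components of $C'$, the zero appears at positions $0$ and $h_1$.

Suppose that $h_1<h_2$, and shear this class so that opposite boundary components are displaced by $h_1$. Then $C$ has no horizontal cross curve and $C'$ has exactly one, $\delta$. By Corollary~\ref{cor:single}, $\delta\in T$. But $\delta$ meets the core of $C'$ once and misses the core of the equivalent cylinder $C$. This contradiction gives $h_1=h_2$.

Consequently, the two darts of $F$ on each side of $D_2$ are diametrically opposite, whatever the lengths of the facets. Starting from the aligned surface, shear $\fD$ by a full twist of $D_1$. This is a half twist of $D_2$. The vertical trajectories through $F$ now form a single cylinder, which passes through $a$, $b$ and $s$. This cylinder persists when $F$ is lengthened. As in the proof of Lemma~\ref{lem:nested}, its class meets no edge outside $F$, so the class contains no other cylinder. Lemma~\ref{lem:fill} completes the proof.
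\end{proof}

\begin{prop}\label{prop:B}
In Case B, $\cM$ is as in (1), (2) or (3) of Theorem~\ref{thm:main}.
\end{prop}

\begin{proof}
Take a surface filled by one cylinder, with core curve $\gamma$.

Suppose that some facet is a single edge $s$. It has two visitors, so by Lemma~\ref{lem:compat}(i) every other facet is one edge or two edges of equal length. Thus all edges lie in $\Lambda$. By Lemma~\ref{lem:nested}, the core of the vertical cylinder through $s$ lies in $T$, and hence in $\Lambda$. Lemma~\ref{lem:torelli} applies. (This subcase also follows from \cite[Theorem~7.2]{AW}.)

If some facet had two edges, Lemma~\ref{lem:nested} would give a class of two vertical cylinders of circumference $h_1$, contrary to Lemma~\ref{lem:notwin}.

We may therefore assume that there are $m$ facets of three edges each. By Lemmas~\ref{lem:nested} and~\ref{lem:PF}, the edges of a facet have the same projection. Using these projections as a basis, identify $T_0/\bR\sigma$ with $\bR^m/\bR(1,\dots,1)$. The top of the cylinder becomes a closed lattice path of $3m$ steps that uses each basis vector three times. Let $P$ be its convex hull, which has dimension $m-1$.

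The path visits each vertex of $P$ at least twice. Indeed, suppose that a vertex is visited once. Choose $v\in T_0$ whose minimum on $P$ is attained only there, and add $\varepsilon v$ to $\operatorname{Im}\omega$. The top of the cylinder becomes a single saddle connection. It does not appear on the bottom, since $X$ is not a torus. After a shear, the cylinder has exactly one vertical cross curve $\delta$, and $\delta\in T$ by Corollary~\ref{cor:single}. The integer $\delta\cdot e$ is then constant on each facet. So $3$ divides $\sum_e\delta\cdot e=\delta\cdot\gamma=\pm1$, which is absurd.

The \emph{level} of a lattice point is the sum of its coordinates modulo $m$. The path visits each level three times, so $P$ has at most one vertex on each level. Hence $P$ is a simplex, with one vertex $p_i$ on each level $i$. Of the three steps from level $i$ to level $i+1$, at least two start at $p_i$ and at least two end at $p_{i+1}$. So $p_{i+1}-p_i$ is a basis vector. These $m$ differences sum to zero in the quotient, so each basis vector occurs once. Thus $P$ is unimodular, and its only lattice points are its vertices. The path must run three times around the cycle $p_0,\dots,p_{m-1}$. In other words, the facets appear along the top in a fixed cyclic order, repeated three times. The same argument applies to the bottom.

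Translation by one third of the circumference therefore preserves the facets on both sides. Take the quotient of the cylinder by this translation, and glue each facet on the top to the same facet on the bottom. We obtain a degree three translation cover $X\to X'$. The surface $X'$ has one cylinder, one vertex and $2r-1$ edges, so $X'\in\cH(2r-2)$. The construction persists when $\operatorname{Re}\omega$ varies in $T$. Hence $T$ is contained in the pullback of $H^1(X';\bR)$, and the two spaces are equal by dimension. So $\cM$ is the full locus of these covers.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
In Case A, Proposition~\ref{prop:equal} applies if the two circumferences are equal, and Proposition~\ref{prop:golden} applies if they are not. Case B is Proposition~\ref{prop:B}.
\end{proof}

\end{document}
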